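\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{Step #1.} \emph{#2}\par\nopagebreak}

\DeclareMathOperator{\Ass}{Ass}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\length}{length}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fk}{\mathfrak{k}}
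\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fK}{\mathfrak{K}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\oR}{\overline{R}}
\newcommand{\sat}[1]{^{\langle #1\rangle}}

\begin{document}
\title{Uniform bounds on symbolic powers in normal rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every normal excellent ring of finite Krull dimension, in any characteristic, has a constant $C$ such that $I^{(Cn)}\subseteq I^n$ for all ideals $I$ and all $n$. For regular rings this is due to Ein--Lazarsfeld--Smith, Hochster--Huneke, Ma--Schwede, and Murayama. We then determine exactly which quasi-excellent rings of finite dimension have such a constant. For a complete local domain, one exists if and only if the normalization map is bijective on spectra. This settles a question of Huneke, Katz, and Validashti. We also show that Murayama's containments hold, with the same exponents, in every reduced quasi-excellent ring of finite dimension, up to a uniform power of an element vanishing on the singular locus.
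\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $I$ be an ideal in a Noetherian ring $R$, and let $W(I)$ be the set of nonzerodivisors on $R/I$. The \textsl{symbolic powers} of $I$ are the ideals
\[
  I^{(n)}\coloneqq I^nR_{W(I)}\cap R .
\]
Zariski \cite{Zar51} and Schenzel \cite{Sch85} studied when they define the $I$-adic topology. Swanson \cite{Swa00} showed that when they do, there is a constant $C$, depending on $I$, with
\begin{equation}\label{eq:ustp}
  I^{(Cn)}\subseteq I^n\qquad\text{for all }n\ge1 .
\end{equation}
The ring $R$ has the \textsl{uniform symbolic topology property} if one constant works for all ideals. Regular rings of finite dimension have this property. More precisely, in a regular ring one may take for $C$ the largest analytic spread of $I$ at an associated prime. This was proved in equal characteristic in \cite{ELS01,HH02}, for radical ideals in excellent rings of mixed characteristic in \cite{MS18}, and in general by Murayama \cite[Theorem A]{Mur}. For a recent sharpening for radical ideals in regular rings, see \cite{BHM}.

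Huneke, Katz, and Validashti asked whether every complete local domain has a constant that works for all prime ideals \cite{HKV09}, \cite[Question 1.1]{HKV15}. They later observed that some condition on the normalization is needed even for the two topologies to agree \cite{HKV21}. Normal rings are therefore the central case.

The known positive answers restrict the singularities. They cover isolated singularities that are $F$-finite or essentially of finite type over a field of characteristic zero \cite{HKV09}, many abelian extensions of regular rings \cite{HK19}, and diagonally $F$-regular rings \cite{CRS20}. Polstra \cite{Pol} treated $F$-finite normal domains having a finite extension that is strongly $F$-regular away from isolated points. Most recently, Luo and Polstra \cite{LP} obtained explicit constants for $F$-finite strongly $F$-regular local rings and for complex singularities of klt type. To our knowledge, the problem was open for normal complex affine threefolds.

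\subsection{Main theorem}
We show that normality is enough.

\begin{alphthm}\label{thm:A}
Let $R$ be a normal quasi-excellent ring of finite Krull dimension. Then there is an integer $C$ such that, for every ideal $I\subseteq R$ and every $n\ge1$,
\[
  I^{(Cn)}\subseteq I^n .
\]
\end{alphthm}

The theorem applies to complete normal local domains of all characteristics and to normal domains of finite type over a field or over $\mathbf Z$. Our proof gives no explicit value of $C$. No bound in terms of dimension and multiplicity is possible: in $k[x,y,z]/(xy-z^j)$ the prime $\fp=(x,z)$ has $\fp^{(jn)}=(x^n)\not\subseteq\fp^{n+1}$, which forces $C\ge j$.

\subsection{A classification and a containment with multipliers}
Normality can be weakened to a condition that is also necessary.

\begin{alphthm}\label{thm:B}
For a quasi-excellent ring $R$ of finite Krull dimension, the following are equivalent.
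\begin{enumerate}[label=$(\roman*)$]
\item There is a constant $C$ such that \eqref{eq:ustp} holds for all ideals $I$.
\item There is a constant $C$ such that \eqref{eq:ustp} holds for all prime ideals $I$.
\item For every maximal ideal $\fm$, the ring $R_\fm$ has exactly one associated prime, and if $\dim R_\fm\ge2$, then the normalization map of $(\widehat{R_\fm})_{\mathrm{red}}$ is bijective on spectra.
\end{enumerate}
In particular, a complete local domain $R$ with normalization $\oR$ satisfies $(i)$ and $(ii)$ if and only if $\Spec\oR\to\Spec R$ is bijective.
\end{alphthm}

This answers the question of Huneke, Katz, and Validashti for every complete local domain. The answer can be negative even if the symbolic and adic topologies agree for every prime. This happens for $k[[x,y,z]]/(z^2-xyz+y^3)$; see Example \ref{ex:surface}.

One ingredient of Theorem \ref{thm:A} is the following extension of \cite[Theorems A and B]{Mur} to singular rings.

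\begin{alphthm}\label{thm:C}
Let $R$ be a reduced quasi-excellent ring of finite Krull dimension, and let $c\in R$ be such that $R_c$ is regular. Then there is an integer $N$ with the following property. Let $I$ be an ideal, and let $h\ge1$ bound the analytic spread of $IR_\fp$ for all $\fp\in\Ass_R(R/I)$. Then for all $n\ge1$ and all integers $s_1,\dots,s_n\ge0$ with sum $s$,
\[
  c^{Nn}\,I^{(s+nh)}\subseteq\prod_{i=1}^nI^{(s_i+1)} .
\]
In particular, $c^{Nn}I^{(hn)}\subseteq I^n$.
\end{alphthm}

For $c=1$ this is Murayama's containment for complete regular local rings, to which he reduces the case of all regular rings. In equal characteristic, results of this kind for the Jacobian ideal are due to Hochster and Huneke \cite[Theorem 3.7]{HH02} and Takagi \cite[Theorem 4.6]{Tak06}. The lack of such multipliers in mixed characteristic is pointed out in \cite[\S1]{Pol}.

\subsection{Discussion of the proof strategy}
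For Theorem \ref{thm:C} we follow Murayama's argument \cite[\S4]{Mur}, which extracts a root of an element of $I^{(s+nh)}$ and applies a Brian\c{c}on--Skoda theorem in a big Cohen--Macaulay algebra $B$. Regularity enters his argument through the flatness of $B$. We replace flatness by a uniform annihilator for $\Tor_1(-,B)$.

Given Theorem \ref{thm:C}, the bootstrapping method of Huneke, Katz, and Validashti \cite{HKV09,HK19,HK24} reduces Theorem \ref{thm:A} to a statement about one power at a time: for every $r$ there is a $b$, independent of $I$, with $I^{(b)}\subseteq I^r$. We prove this in three steps. Let $f\in I^{(b)}$ with $b$ large.
\begin{enumerate}
\item We find a fixed projective alteration $Y\subseteq\mathbf P^m_R$ and a fixed degree $k$ with the following property. Consider the forms of degree $k$ that vanish on the preimage of $V(I)$ in $Y$ after inverting $W(I)$, and let $\fa$ be the ideal sheaf that they generate on $\mathbf P^m_R$. Then $f$ is integral over a high power of $\fa\mathcal O_Y$. The bound on the degree comes from applying Theorem \ref{thm:C} to cones over regular charts, with $c$ the homogenizing variable.
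\item Since $f$ is constant on the fibers of $\mathbf P^m_R\to\Spec R$, it follows that $f$ lies in a high power of $\fa$ itself. This is the only step that uses normality.
\item Since the degree is bounded, elimination theory shows that every valuation $v$ of $R$ lifts to a point of $\mathbf P^m$ at which $\fa$ has value at least a fixed multiple of $v(I)$. Evaluating $f$ at this point shows that $v(f)/v(I)$ is large.
\end{enumerate}

\subsection{Outline}
In \S\ref{sect:prelim} we state the results that we quote. Theorem \ref{thm:C} is proved in \S\ref{sect:mult}. The three steps above are prepared in \S\ref{sect:three} and combined in \S\ref{sect:main} to prove Theorem \ref{thm:A}. Theorem \ref{thm:B} is proved in \S\ref{sect:class}.

\subsection*{Conventions}
Rings are commutative and unital. The integral closure of an ideal $J$ is $\overline J$. We use its standard properties, including the valuative criterion, as found in \cite{SH06}. Big Cohen--Macaulay algebras are balanced.

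\section{Preliminaries}\label{sect:prelim}
\subsection{Symbolic powers}
We have $I^{(1)}=I$, and $I^nR_W\cap R\subseteq I^{(n)}$ for every multiplicative set $W\subseteq W(I)$. For any multiplicative set $W$, the ideal $JR_W\cap R$ is the kernel of $R\to(R/J)_W$, so its formation commutes with flat base change.

Quasi-excellence passes to algebras essentially of finite type. If $R$ is reduced and quasi-excellent, then its regular locus is open, and its normalization is finite and commutes with the base changes $R\to\widehat{R_\fp}$. In particular, normal quasi-excellent domains are locally analytically irreducible, which gives the following.

\begin{theorem}[{\cite[Lemma 3 on p.\ 33]{Zar51}, \cite[Theorem 1]{Sch85}}]\label{thm:zariski}
Let $\fk$ be a prime ideal in a normal quasi-excellent domain. For every $r$ there is a $q$ with $\fk^{(q)}\subseteq\fk^r$.
\end{theorem}

\subsection{Uniform Artin--Rees and Brian\c{c}on--Skoda theorems}
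\begin{theorem}[{\cite{Hun92,MMRS}}]\label{thm:uniform}
Let $R$ be a quasi-excellent ring of finite dimension.
\begin{enumerate}[label=$(\roman*)$]
\item For finitely generated modules $M_0\subseteq M$, there is an $\ell$ such that $J^{n+\ell}M\cap M_0\subseteq J^nM_0$ for all ideals $J$ and all $n\ge0$.
\item If $R$ is reduced, there is a $\kappa$ such that $\overline{J^{n+\kappa}}\subseteq J^n$ for all ideals $J$ and all $n\ge0$.
\end{enumerate}
\end{theorem}

Huneke proved this for rings essentially of finite type over an excellent local ring or over $\mathbf Z$, and for $F$-finite rings. The general case is due to Ma, McDonald, R.G., and Schwede.

\subsection{Big Cohen--Macaulay algebras}
\begin{theorem}\label{thm:bcm}
Let $A$ be a complete Noetherian local domain.
\begin{enumerate}[label=$(\roman*)$]
\item There is a big Cohen--Macaulay $A$-algebra $B$ such that $\overline{J^{h+j}}\subseteq J^{j+1}B$ for every ideal $J\subseteq A$ generated by $h$ elements and every $j\ge0$.
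\item For every big Cohen--Macaulay $A$-algebra $B$ and every ideal $J\subseteq A$, we have $JB\cap A\subseteq\overline J$.
\end{enumerate}
\end{theorem}

For $(i)$ in residue characteristic $p$, take the $p$-adic completion of the absolute integral closure. It is big Cohen--Macaulay by \cite{HH92,Bha}, and the containment is \cite[Corollary C]{MMRS}. In equal characteristic zero, use \cite[(7.7) and Theorem 7.14.3]{AS07}. See also \cite[\S3]{Mur}. Part $(ii)$ holds because $B$ is solid and solid closure is contained in integral closure \cite{Hoc94}.

\subsection{Local uniformization}
We use Gabber's theorem in the following form.

\begin{theorem}\label{thm:gabber}
Let $R$ be a quasi-excellent domain. There are a finite extension $L$ of $\Frac R$ and finitely many regular, finitely generated $R$-subalgebras $R_i\subseteq L$ such that every valuation ring of $L$ containing $R$ contains some $R_i$.
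\end{theorem}

\begin{proof}
By \cite[Expos\'e VII, Th\'eor\`eme 1.1]{ILO14}, $\Spec R$ has a finite covering in the alteration topology by regular integral schemes, which we may take to be affine. By \cite[Expos\'e II, Th\'eor\`eme 3.2.1]{ILO14}, there are an integral scheme $Y$, proper, surjective, and generically finite over $\Spec R$, and a finite open covering of $Y$ each of whose members maps dominantly, over $R$, to one of these affine schemes. Let $L$ be the function field of $Y$, and let the $R_i$ be the resulting images of the coordinate rings. Every valuation ring of $L$ containing $R$ has a center on $Y$, so it contains some $R_i$.
\end{proof}

\section{Uniform symbolic multipliers}\label{sect:mult}
\subsection{Big Cohen--Macaulay algebras are flat up to a fixed element}
The first half of the next proof is a variant of known results on annihilators of cohomology \cite{IT,Kim}. We need a form that is uniform over maximal ideals of different heights.

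\begin{lemma}\label{lem:colon}
Let $R$ be a quasi-excellent domain with a dualizing complex, and let $c\neq0$ be such that $R_c$ is regular. There is an integer $N$ with the following property. Let $\fm$ be a maximal ideal, $B$ a big Cohen--Macaulay $R_\fm$-algebra, and $\fq\subseteq R$ an ideal containing a power of $\fm$. Then for $u\in R$ and $g\in B$,
\[
  ug\in\fq B\quad\Longrightarrow\quad c^Ng\in(\fq:_Ru)B .
\]
\end{lemma}

\begin{proof}
The ring $R$ has finite dimension. By Aoki's theorem \cite{Aok21}, $D^b(\operatorname{mod}R)$ has a strong generator $G$. This means that every object is obtained from $G$ using finite sums, shifts, summands, and a bounded number of cones.

In the Verdier quotient by the perfect complexes, $G$ is isomorphic to a shift of a finitely generated module $G'$ with $G'_c$ projective, namely a high syzygy. Multiplication by a power of $c$ on $G'$ factors through a finite free module, so it is zero in the quotient. If $c^i$ and $c^j$ annihilate two vertices of a triangle, then $c^{i+j}$ annihilates the third. Hence there is an $a$ such that, for every finitely generated module $M$, multiplication by $c^a$ factors in the derived category as $M\to F\to M$ with $F$ perfect.

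Let $D$ be a dualizing complex, shifted so that its generic stalk is in degree zero. Then $D_c$ is an invertible $R_c$-module, so $R_c$ is a summand of $D_c^{\oplus r}$ for some $r$. Clearing denominators gives maps $R\to D^{\oplus r}\to R$ whose composition is $c^b$ for some $b$. Set $N=a+b$.

Now localize at $\fm$, and put $d=\dim R_\fm$. Represent $F$ by a bounded complex of finite free modules, and $D$ by a complex of injective modules in cohomological degrees $[0,d]$. Let $F'\subseteq F$ be the subcomplex of terms in cohomological degrees $\ge-d$. Multiplication by $c^N$ on $M$ factors as
\[
  M\longrightarrow F\longrightarrow F\otimes D^{\oplus r}\longrightarrow F\longrightarrow M .
\]
The complex $(F/F')\otimes D^{\oplus r}$ is a bounded complex of injectives in negative degrees, so it receives no nonzero map from $M$. Thus $M\to F\otimes D^{\oplus r}$ lifts to $F'\otimes D^{\oplus r}$, and multiplication by $c^N$ factors through $F'$. It follows that $c^N\Tor_{d+1}^{R_\fm}(M,X)=0$ for every $R_\fm$-module $X$.

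Take $M=R/(\fq+uR)$, and choose a system of parameters $\underline x$ of $R_\fm$ that annihilates $M$. The Koszul complex $K(\underline x;B)$ resolves $B/\underline xB$, and $K(\underline x;M)$ has zero differential. Therefore
\[
  M\otimes^{\mathbf L}B/\underline xB\simeq\bigoplus_{i=0}^d\bigl(M\otimes^{\mathbf L}B\bigr)[i]^{\oplus\binom di}.
\]
So $\Tor_1(M,B)$ is a summand of $\Tor_{d+1}(M,B/\underline xB)$ and is killed by $c^N$. To finish, tensor the exact sequence
\[
  0\longrightarrow R/(\fq:u)\overset{u}{\longrightarrow}R/\fq\longrightarrow M\longrightarrow0
\]
with $B$. The kernel of $u\colon B/(\fq:u)B\to B/\fq B$ is a quotient of $\Tor_1(M,B)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:C}}
We allow an arbitrary multiplicative set.

\begin{theorem}\label{thm:mult}
Let $R$ and $c$ be as in Theorem \ref{thm:C}. There is an integer $N\ge1$ with the following property. Let $I$ be an ideal and $W$ a multiplicative set, and write $I\sat j=I^jR_W\cap R$. Let $h\ge1$ bound the analytic spread of $IR_\fp$ for all primes $\fp\supseteq I$ disjoint from $W$. Then for all $n\ge1$ and $s_1,\dots,s_n\ge0$ with sum $s$,
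\[
  c^{Nn}I\sat{s+nh}\subseteq\prod_{i=1}^nI\sat{s_i+1}.
\]
\end{theorem}

Theorem \ref{thm:C} is the case $W=W(I)$. Indeed, a prime disjoint from $W(I)$ lies in an associated prime of $R/I$, and analytic spread does not increase under localization.

\begin{proof}
\step{1}{We may assume that $R$ is a domain with a dualizing complex and infinite residue fields, and that $c\ne0$.}
By \cite[Theorem 6.5]{Lyu}, there is a faithfully flat \'etale map $R\to R_1$ such that $R_1$ has a dualizing complex. Let $R_2$ be the localization of $R_1[X]$ at the polynomials whose coefficients generate the unit ideal. Its residue fields are infinite, because $X^i-X^j$ is a unit for $i\neq j$. The ring $R_2$ is reduced, quasi-excellent, and faithfully flat over $R$. It has a dualizing complex, and $(R_2)_c$ is regular. The ideals $I\sat j$ commute with flat base change, and analytic spread does not increase under local homomorphisms. So we may replace $R$ by $R_2$.

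Next let $R'$ be the product of the quotients of $R$ by its minimal primes. Since $R_c=R'_c$, there is an $a$ with $c^aR'\subseteq R$. Then $c^a(IR')\sat j\subseteq I\sat j$ for all $j$. Thus if $N$ works for each factor of $R'$, then $N+a$ works for $R$. Factors in which $c=0$ require no proof.

\smallskip
Let $N$ be as in Lemma \ref{lem:colon} and $\kappa$ as in Theorem \ref{thm:uniform}$(ii)$. Put $e=s+nh$ and $\fb=\prod_iI\sat{s_i+1}$, and fix $f\in I\sat e$. Fix a maximal ideal $\fm$ and a minimal prime $\fz$ of $\widehat{R_\fm}$, and put $A=\widehat{R_\fm}/\fz$. Since $R$ is universally catenary, $\dim A=\dim R_\fm$. Let $g$ be an $e$-th root of $f$ in an algebraic closure of $\Frac A$. Then $A[g]$ is a complete local domain. Let $B$ be an $A[g]$-algebra as in Theorem \ref{thm:bcm}$(i)$. It is also big Cohen--Macaulay over $A$ and over $R_\fm$.

\step{2}{For each $i$ there is a $w_i\in W$ with $w_ig^{s_i+h}\in I^{s_i+1}B$.}
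It suffices to show that the ideal $\{w\in R\mid wg^{s_i+h}\in I^{s_i+1}B\}$ lies in no prime $\fp$ disjoint from $W$. This is clear if $I\not\subseteq\fp$. Otherwise, choose $J\subseteq I$ with $h$ generators such that $JR_\fp$ is a reduction of $IR_\fp$. Since $f\in I^eR_\fp$, there is a $w\notin\fp$ with $wf\in\overline{J^e}$. Then $(wg)^e\in\overline{J^eA[g]}$, so $wg\in\overline{JA[g]}$. Hence
\[
  w^{s_i+h}g^{s_i+h}\in\overline{J^{s_i+h}A[g]}\subseteq J^{s_i+1}B\subseteq I^{s_i+1}B .
\]

\step{3}{For every $j\ge1$, we have $c^{Nn}f\in(\fb+\fm^j)B$.}
The element $w_i$ is a nonzerodivisor modulo $I\sat{s_i+1}$. By the Artin--Rees lemma, for $j'\gg0$,
\[
  \bigl(I\sat{s_i+1}+\fm^{j'}\bigr):w_i\subseteq I\sat{s_i+1}+\fm^j .
\]
Step 2 and Lemma \ref{lem:colon} now give $c^Ng^{s_i+h}\in(I\sat{s_i+1}+\fm^j)B$. Multiply these $n$ relations and use $g^e=f$.

\step{4}{Conclusion.}
Let $\fr=(\fb+\fm^j):_Rc^{Nn}f$. By Step 3 and Lemma \ref{lem:colon}, applied to $1\in B$, we have $c^N\in\fr B$. So $c^N\in\overline{\fr A}$ by Theorem \ref{thm:bcm}$(ii)$. This holds for every $\fz$, so $c^N$ is integral over $\fr\widehat{R_\fm}$. As $\fr\supseteq\fm^j$, we get $c^N\in\overline\fr$, and then $c^{N(\kappa+1)}\in\overline{\fr^{\kappa+1}}\subseteq\fr$. Thus
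\[
  c^{N(n+\kappa+1)}f\in\fb+\fm^j
\]
for all $\fm$ and $j$. By Krull's intersection theorem this element lies in $\fb$. The constant $N(\kappa+2)$ therefore has the required property.
\end{proof}

\section{Three uniform statements}\label{sect:three}
\subsection{Equations of bounded degree}
Let $R$ be a domain, $L$ a field containing $R$, and $E\subseteq L$ an $R$-submodule. Products and powers of such submodules are taken inside $L$. For an ideal $I\subseteq R$, put
\[
  E(I)\coloneqq\{e\in E\mid we\in IE\text{ for some }w\in W(I)\}.
\]
If $E\subseteq E'$, then $E(I)\subseteq E'(I)$. For any $E'$, we have $E(I)\,E'\subseteq(EE')(I)$.

\begin{proposition}\label{prop:degree}
Let $R$ be a quasi-excellent domain of finite dimension. There are a finite extension $L$ of $\Frac R$, a nonzero finitely generated $R$-submodule $E\subseteq L$, and an integer $h\ge1$ such that
\[
  I^{(2hn)}E^nV\subseteq E(I)^nV
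\]
for every proper ideal $I$, every $n\ge1$, and every valuation ring $V$ of $L$ containing $R$.
\end{proposition}

\begin{proof}
Take $L$ and the $R_i$ from Theorem \ref{thm:gabber}. Let $E_i\subseteq R_i$ be the $R$-submodule spanned by $1$ and finitely many algebra generators. Consider the graded domain
\[
  T_i=\bigoplus_{k\ge0}E_i^kt^k\subseteq L[t].
\]
It is finitely generated over $R$ and contains $t$, and $(T_i)_t=R_i[t,t^{-1}]$ is regular. Choose $N$ so that Theorem \ref{thm:mult} holds for all the pairs $(T_i,t)$, and choose $h\ge\max_i\dim T_i$. Set $F_i=E_i^{2N}$ and $E=\prod_iF_i$.

Let $f\in I^{(2hn)}$ and $W=W(I)$. We have
\[
  I(T_i)_W\cap T_i=\bigoplus_{k\ge0}(E_i^k)(I)\,t^k .
\]
By Theorem \ref{thm:mult}, the element $t^{2Nn}f$ lies in the $2n$-th power of this ideal. Comparing terms of degree $2Nn$ gives
\[
  f\in\sum_{k_1+\dots+k_{2n}=2Nn}(E_i^{k_1})(I)\cdots(E_i^{k_{2n}})(I).
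\]
In each summand at least $n$ of the indices satisfy $k_j\le2N$. The corresponding factors lie in $F_i(I)$, because $1\in E_i$. The other factors lie in $R_i$. Hence $f\in F_i(I)^nR_i$.

Given $V$, choose $i$ with $R_i\subseteq V$. Then $F_iV=V$, so
\[
  F_i(I)\,EV=F_i(I)\prod_{j\ne i}F_j\,V\subseteq E(I)V .
\]
Therefore $fE^nV\subseteq(F_i(I)E)^nV\subseteq E(I)^nV$.
\end{proof}

\subsection{A uniform Chevalley lemma}
The next proposition compares vanishing on a subscheme of affine space over $R$ with vanishing on the whole affine space, for functions that come from $R$. The proof applies Theorem \ref{thm:zariski} to a single prime ideal.

\begin{proposition}\label{prop:chevalley}
Let $R$ be a normal quasi-excellent domain of finite dimension. Let $S\supseteq R$ be a domain whose fraction field is finite over $\Frac R$. Let $\pi\colon P=R[z_1,\dots,z_m]\to S$ be a surjection of $R$-algebras with kernel $\fk$. For every $r$ there is an $n$ such that, for every ideal $\fa\subseteq P$ containing $\fk$,
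\[
  R\cap\overline{\pi(\fa)^n}\subseteq\fa^r .
\]
\end{proposition}

\begin{proof}
Let $P'=S[z_1,\dots,z_m]\supseteq P$, and let $\fD\subseteq P'$ be the prime ideal generated by the elements $z_i-\pi(z_i)$. The composition $P\to P'\to P'/\fD=S$ is $\pi$.

The local map $P_\fk\to P'_\fD$ is a localization of the finite flat map $(\Frac R)[z]\to(\Frac S)[z]$. So it is faithfully flat, and $\fD^eP'_\fD\subseteq\fk P'_\fD$ for some $e$. Hence $\fD^{ej}\cap P\subseteq\fk^{(j)}$ for all $j$. Since $P$ is normal, Theorem \ref{thm:zariski} provides a $q$ with
\begin{equation}\label{eq:diag}
  \fD^q\cap P\subseteq\fk^r .
\end{equation}
The $P$-module $P'/\fD^q$ is finitely generated, because each $\fD^j/\fD^{j+1}$ is finitely generated over $P'/\fD=P/\fk$. Let $\ell$ be the constant of Theorem \ref{thm:uniform}$(i)$ for the inclusion of $P$-modules
\[
  P/(\fD^q\cap P)\subseteq P'/\fD^q .
\]
Let $\kappa$ be the constant of Theorem \ref{thm:uniform}$(ii)$ for $S$, and set $n=q+r+\ell+\kappa$.

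Let $f\in R\cap\overline{\pi(\fa)^n}$. Then $f\in\pi(\fa)^{q+r+\ell}$ in $S$. Regard $S$ as the ring of constants in $P'$. For $a\in P$ we have $\pi(a)-a\in\fD$, so $\pi(\fa)\subseteq\fa P'+\fD$. Thus
\[
  f\in(\fa P'+\fD)^{q+r+\ell}\subseteq\fa^{r+\ell}P'+\fD^q .
\]
Since $f\in R$, the constant polynomial $f$ belongs to $P$. By the choice of $\ell$, we get $f\in\fa^r+(\fD^q\cap P)$. This ideal equals $\fa^r$ by \eqref{eq:diag}.
\end{proof}

\subsection{Elimination over valuation rings}
Fix $m\ge0$ and $k\ge1$. For a ring $A$, write $A[Z]_j$ for the module of forms of degree $j$ in $Z_0,\dots,Z_m$. Let $\rho$ be the rank of $A[Z]_{(m+1)k}$. For a submodule $\cF\subseteq A[Z]_k$, let $\Delta(\cF)\subseteq A$ be the ideal generated by the determinants, in the monomial basis, of all $\rho$-tuples of elements of $\cF\cdot A[Z]_{mk}$. By multilinearity, $\Delta$ commutes with extension of scalars.

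Over an algebraically closed field, $\Delta(\cF)=0$ implies that $\cF$ has a common zero in $\mathbf P^m$. Indeed, if there is no common zero, then $\cF$ contains a regular sequence of length $m+1$. The ideal of such a sequence contains all forms of degree greater than $(m+1)(k-1)$. We need a quantitative version of this fact, which is a form of the \L ojasiewicz inequality.

\begin{lemma}\label{lem:elim}
There is an integer $\gamma=\gamma(m,k)$ with the following property. Let $V$ be a valuation ring with algebraically closed fraction field, and let $\cF\subseteq V[Z]_k$ be a finitely generated submodule. Then there is a point $\zeta\in V^{m+1}$, with some coordinate equal to $1$, such that $G(\zeta)^\gamma\in\Delta(\cF)$ for all $G\in\cF$.
\end{lemma}

\begin{proof}
The module $\cF$ is free, so it can be generated by $\mu=\binom{m+k}m$ forms. It suffices to check the conclusion on generators. The ideal $\Delta(\cF)$ is generated by finitely many universal polynomials in their coefficients, so it is principal.

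Suppose that for each $\gamma$ there is a counterexample $(V_\gamma;G_{\gamma,1},\dots,G_{\gamma,\mu})$. Let $(V;G_1,\dots,G_\mu)$ be the ultraproduct of these data with respect to a nonprincipal ultrafilter, and let $\cF$ be spanned by the $G_i$. Then $V$ is a valuation ring with algebraically closed fraction field. The ideal $\Delta(\cF)$ is proper, since the corresponding ideal is proper in each counterexample. So $\fp=\sqrt{\Delta(\cF)}$ is prime.

Monic polynomials over the valuation ring $V/\fp$ split, so its fraction field is algebraically closed. Hence the $G_i$ have a common projective zero over that field. Scale it so that its coordinates lie in $V/\fp$ and one of them is $1$, and lift it to $\zeta\in V^{m+1}$, keeping that coordinate. Then $G_i(\zeta)\in\fp$, so $G_i(\zeta)^{\gamma_0}\in\Delta(\cF)$ for some $\gamma_0$ and all $i$. By \L o\'s's theorem, the same holds in $V_\gamma$ for infinitely many $\gamma$. Taking such a $\gamma\ge\gamma_0$ gives a contradiction.
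\end{proof}

\section{Proof of the main theorem}\label{sect:main}
\begin{proposition}\label{prop:onepower}
Let $R$ be a normal quasi-excellent domain of finite dimension. For every $r$ there is a $b$ such that $I^{(b)}\subseteq I^r$ for all ideals $I$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:uniform}$(ii)$, it suffices to find $b$ with $I^{(b)}\subseteq\overline{I^r}$ for all proper ideals $I$. We first fix data that do not depend on $I$.

Take $L$, $E$, and $h$ from Proposition \ref{prop:degree}, and let $e_0,\dots,e_m$ be nonzero generators of $E$. Let $\fK$ be the kernel of the graded map
\[
  R[Z]\longrightarrow L[t],\qquad Z_i\longmapsto e_it .
\]
Choose $k\ge1$ such that $\fK$ is generated in degrees at most $k$, and let $\gamma=\gamma(m,k)$ be as in Lemma \ref{lem:elim}. For $0\le j\le m$, consider the surjection
\[
  \pi_j\colon P_j=R[Z_0/Z_j,\dots,Z_m/Z_j]\longrightarrow S_j=R[e_0/e_j,\dots,e_m/e_j].
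\]
Choose $n$ so that Proposition \ref{prop:chevalley} holds for every $\pi_j$, with $\gamma r$ in place of $r$. We claim that $b=2hn$ works.

Fix $I$ and $f\in I^{(b)}$. Put
\[
  \cF=\{G\in R[Z]_k\mid wG\in\fK+IR[Z]\text{ for some }w\in W(I)\},
\]
and let $\fa_j\subseteq P_j$ be generated by the elements $G/Z_j^k$ with $G\in\cF$. Since $\fK_k\subseteq\cF$ and $\fK$ is generated in degrees at most $k$, the ideal $\fa_j$ contains $\ker\pi_j$.

\step{1}{We have $f\in\fa_j^{\gamma r}$ for every $j$.}
Let $e\in E(I)$, and write $e=\lambda(e_0,\dots,e_m)$ with $\lambda\in R[Z]_1$. For some $w\in W(I)$, the element $we$ is the value of a linear form with coefficients in $I$. So $w\lambda\in\fK+IR[Z]$, and $Z_j^{k-1}\lambda\in\cF$. This shows that $e_j^{-1}E(I)\subseteq\pi_j(\fa_j)$.

If $V$ is a valuation ring of $L$ containing $S_j$, then $EV=e_jV$. Proposition \ref{prop:degree} therefore gives $f\in\pi_j(\fa_j)^nV$. Hence $f\in\overline{\pi_j(\fa_j)^n}$, and Proposition \ref{prop:chevalley} applies.

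\step{2}{We have $\Delta(\cF)\subseteq I$.}
Let $H_1,\dots,H_\rho\in\cF\cdot R[Z]_{mk}$. There are $w\in W(I)$ and forms $H_i'\in\fK_{(m+1)k}$ with $wH_i\equiv H_i'$ modulo $I$. The module $\fK_{(m+1)k}$ has rank less than $\rho$, because the quotient $E^{(m+1)k}$ is nonzero and torsion-free. So $\det(H_1',\dots,H_\rho')=0$, and $w^\rho\det(H_1,\dots,H_\rho)\in I$. Since $w$ is a nonzerodivisor modulo $I$, the determinant lies in $I$.

\step{3}{We have $f\in\overline{I^r}$.}
Let $V$ be a valuation ring of an algebraic closure of $\Frac R$, with $R\subseteq V$. By Step 2 and Lemma \ref{lem:elim}, there are an index $j$ and a point $\zeta\in V^{m+1}$ with $\zeta_j=1$ such that $G(\zeta)^\gamma\in IV$ for all $G\in\cF$. Consider the $R$-algebra map $P_j\to V$ sending $Z_i/Z_j$ to $\zeta_i$. The ideal $\fa_jV$ is generated by one of the elements $G(\zeta)$, so $\fa_j^\gamma V\subseteq IV$. By Step 1, $f\in I^rV$. The valuative criterion completes the proof.
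\end{proof}

The remaining argument is the bootstrapping of \cite{HKV09,HK19}.

\begin{proof}[Proof of Theorem \ref{thm:A}]
A normal Noetherian ring is a finite product of normal domains, so we may assume that $R$ is a domain. Choose $c\ne0$ with $R_c$ regular, let $N$ be as in Theorem \ref{thm:C}, and let $h=\max\{1,\dim R\}$. Theorem \ref{thm:uniform}$(i)$, applied to $c^NR\subseteq R$, gives an $\ell$ such that
\begin{equation}\label{eq:divide}
  I^{j+\ell}:c^N\subseteq I^j
\end{equation}
for all $I$ and $j$. By Proposition \ref{prop:onepower}, there is a $b\ge1$ with $I^{(b)}\subseteq I^{\ell+1}$ for all $I$. Put $C=b-1+h$. Theorem \ref{thm:C}, with every $s_i=b-1$, gives
\[
  c^{Nn}I^{(Cn)}\subseteq\bigl(I^{(b)}\bigr)^n\subseteq I^{n+\ell n}.
\]
Applying \eqref{eq:divide} $n$ times yields $I^{(Cn)}\subseteq I^n$.
\end{proof}

\section{Proof of the classification}\label{sect:class}
Throughout this section, $R$ is quasi-excellent of finite dimension, and $(i)$, $(ii)$, $(iii)$ are the conditions in Theorem \ref{thm:B}. Clearly $(i)$ implies $(ii)$. We must show that $(iii)$ implies $(i)$ and that $(ii)$ implies $(iii)$. The last sentence of Theorem \ref{thm:B} then follows, since the normalization of a complete local domain of dimension at most one is always bijective on spectra.

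\subsection{Reduction to domains}
\begin{lemma}
It suffices to prove Theorem \ref{thm:B} for domains.
\end{lemma}

\begin{proof}
Suppose that $(ii)$ holds, and let $\fp$ be a minimal prime contained in a maximal ideal $\fm$. The kernel of $R\to R_\fp$ lies in $\fp^{(Cn)}\subseteq\fp^n$ for all $n$, so it vanishes in $R_\fm$. Thus $R_\fm$ embeds in $R_\fp$ and has exactly one associated prime. So under either $(ii)$ or $(iii)$, the ring $R$ is a finite product of rings with one associated prime. We may assume that $\Ass R=\{\fn\}$. Condition $(iii)$ is the same for $R$ and for $R/\fn$. It remains to show that $(ii)$ passes from $R$ to $R/\fn$, and that $(i)$ passes from $R/\fn$ to $R$.

Fix a class of ideals of $R$. Call a finitely generated module $M$ \textsl{good} if there is a $C$ such that, for all $I$ in the class and all $n\geq 1$, the preimage of $I^{Cn}M_{W(I)}$ in $M$ lies in $I^nM$. Let $M_0\subseteq M$, and let $\ell$ be as in Theorem \ref{thm:uniform}$(i)$.

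If $M$ is good with constant $C$, then $M_0$ is good with constant $C(\ell+1)$. Conversely, suppose that $M_0$ and $M/M_0$ are good with constant $C$, and that $u\in M$ maps into $I^{C(Cn+\ell)}M_{W(I)}$. Write $u=u_1+u_0$ with $u_1\in I^{Cn+\ell}M$ and $u_0\in M_0$. Then $u_0$ maps into
\[
  (I^{Cn+\ell}M\cap M_0)_{W(I)}\subseteq I^{Cn}(M_0)_{W(I)},
\]
so $u\in I^nM$. Thus goodness passes to submodules and to extensions.

The module $R/\fn$ embeds in $R$. Taking the class of prime ideals, we see that $(ii)$ passes to $R/\fn$.

Now suppose that the ring $R/\fn$ satisfies $(i)$ with constant $C$, and let $\fn^e=0$. Given $I$, put $J=(I+\fn)R_{W(I)}\cap R$. Then $W(I)\subseteq W(J)$ and $J^e\subseteq I$. So the preimage of $I^{Cen}(R/\fn)_{W(I)}$ in $R/\fn$ lies in
\[
  (J/\fn)^{(Cen)}\subseteq(J/\fn)^{en}\subseteq I^n(R/\fn).
\]
Hence the $R$-module $R/\fn$ is good for the class of all ideals. Intersecting a composition series of $R_\fn$ with $R$ gives a finite filtration of $R$ whose factors are isomorphic to ideals of $R/\fn$. Therefore $R$ is good.
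\end{proof}

From now on $R$ is a domain with normalization $\oR$. Condition $(iii)$ says that
\begin{equation}\label{eq:inj}
  \Spec\bigl(\oR\otimes_R\widehat{R_\fm}\bigr)\longrightarrow\Spec\widehat{R_\fm}
\end{equation}
is injective for each maximal ideal $\fm$ of height at least two.

\subsection{Sufficiency}
Assume $(iii)$. Let $\Sigma$ be the set of maximal ideals of height one at which $R$ is not normal. These are minimal primes of the conductor, so $\Sigma$ is finite.

Every prime $\fq\notin\Sigma$ has exactly one prime of $\oR$ above it. If $\fq$ lies in a maximal ideal of height at least two, this follows from \eqref{eq:inj} by faithful flatness. Otherwise $R_\fq$ is normal.

\begin{lemma}\label{lem:norm}
Let $\fq\notin\Sigma$ be a prime, let $\fq'\subseteq\oR$ lie over it, and put $S=R/\fq$ and $S'=\oR/\fq'$. Let $e$ be the degree of the extension of fraction fields and $\Nm$ its norm. For $0\ne g\in S'$, the element $\Nm(g)/g^e$ is a unit in the normalization of $S'$.
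\end{lemma}

\begin{proof}
This is clear if $\fq$ is zero or maximal. In the other cases, every maximal ideal containing $\fq$ has height at least two.

Suppose that $\dim S=1$. The maximal ideals over $\fm$ in the normalization of $S$ correspond to the minimal primes of $S\otimes_R\widehat{R_\fm}$. The same holds for $S'$, compatibly. By \eqref{eq:inj}, each discrete valuation of the normalization of $S$ therefore has a unique extension $v$ to $\Frac S'$. Thus $v(\Nm(g))=e\,v(g)$ for all such $v$, as required.

Suppose that $\dim S\ge2$. We show that the field extension is purely inseparable, so that $\Nm(g)=g^e$. If it is not, there is a $\theta\in S'$ whose minimal polynomial $F$ is separable of degree $r\ge2$ and has coefficients in $S$. Let $\delta\neq0$ be its discriminant, and let $\fP\subseteq S$ be a prime of height at least two. Choose $0\ne y\in\fP\cap\delta S$, and choose $x\in\fP$ outside the minimal primes of $yS$.

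The element $y^rF(x/y)$ lies in $\fP$, so it lies in some prime $\fp$ of height at most one. If $y\in\fp$, then $x\in\fp$, contrary to the choice of $x$. So $y\delta\notin\fp$, and $F$ is separable and has a root over the residue field of $\fp$. Hence $S[\theta]=S[T]/(F)$ has at least two primes over $\fp$, and so does $S'$. This contradicts the injectivity of $\Spec S'\to\Spec S$.
\end{proof}

\begin{lemma}\label{lem:null}
For $g\in\oR$, put $\fd(g)=g\oR\cap R$. There is an $e$ such that $g^e\in\fd(g)\oR_\fm$ for all $g\in\oR$ and all maximal ideals $\fm\notin\Sigma$ of $R$.
\end{lemma}

\begin{proof}
Let $\fs$ be the product of the ideals in $\Sigma$. For an ideal $\fc\subseteq R$, consider the following statement: there is an $e\ge1$ such that
\[
  \fs^eg^e\subseteq\fd(g)\oR+\fc\oR\qquad\text{for all }g\in\oR .
\]
It suffices to prove it for $\fc=0$. The statement holds for $\fc=R$ and for $\fc\in\Sigma$, and it passes to products and to larger ideals. So if it fails, an ideal that is maximal among those for which it fails is a prime $\fq\notin\Sigma$.

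Use the notation of Lemma \ref{lem:norm}, writing $e_0$ for the degree. Choose $a\in R\setminus\fq$ that multiplies the normalization of $S$ into $S$ and the normalization of $S'$ into $S'$. Given $g\in\oR$ with image $\bar g\in S'$, lift $a\Nm(\bar g)\in S$ to $u\in R$. By Lemma \ref{lem:norm},
\[
  u\in g\oR+\fq'\qquad\text{and}\qquad a^2g^{e_0}\in u\oR+\fq' .
\]
Choose $j$ with $\fq'^{\,j}\subseteq\fq\oR$, and suppose that $\oR$ is generated by $\mu$ elements as an $R$-module. Then $u^j$ multiplies $\oR/g\oR$ into $\fq(\oR/g\oR)$. The annihilator of this $R$-module is $\fd(g)$, so $u^{j\mu}\in\fd(g)+\fq$ by the Cayley--Hamilton theorem. Consequently
\[
  (a^2g^{e_0})^{j^2\mu}\in\fd(g)\oR+\fq\oR .
\]
The statement holds for the larger ideal $\fq+a^{2j^2\mu}R$. Multiplying that containment by $g^{e_0j^2\mu}$ proves the statement for $\fq$, a contradiction.
\end{proof}

\begin{proof}[Proof that $(iii)$ implies $(i)$]
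Let $C$ be the constant of Theorem \ref{thm:A} for $\oR$, let $\kappa$ be the constant of Theorem \ref{thm:uniform}$(ii)$ for $R$, and let $e$ be as in Lemma \ref{lem:null}. Let $I$ be a nonzero ideal, and let $f\in I^{(Ce(\kappa+1)^2n)}$. We show that $f\in I^nR_\fm$ for every maximal ideal $\fm\supseteq I$.

If $\fm\in\Sigma$, then $\fm$ is minimal over $I$, and the claim is immediate. Suppose that $\fm\notin\Sigma$. Put $W=W(I)$ and $\fb=I^{\kappa+1}\oR_W\cap\oR$. Since $I^{\kappa+1}\oR\cap R\subseteq\overline{I^{\kappa+1}}\subseteq I$, we have $\fb\cap R\subseteq I$. By Lemma \ref{lem:null}, $g^e\in I\oR_\fm$ for all $g\in\fb$. So $\fb^e$ is integral over $I\oR_\fm$.

On the other hand, $W\subseteq W(\fb)$, and hence $f\in\fb^{(Ce(\kappa+1)n)}\subseteq\fb^{e(\kappa+1)n}$. Thus $f$ is integral over $I^{(\kappa+1)n}\oR_\fm$, and therefore over $I^{(\kappa+1)n}R_\fm$. It follows that $f\in I^nR_\fm$.
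\end{proof}

\subsection{Necessity}
Let $c\ne0$ lie in the conductor of $R\subseteq\oR$. Let $Q\subseteq\oR$ be a prime not containing $c$, and suppose that $\fp=Q\cap R$ satisfies \eqref{eq:ustp}. We have $R_\fp=\oR_Q$. So for $g\in Q$ and all $n$, we get $cg^{Cn}\in\fp^{(Cn)}\subseteq\fp^n$. Therefore
\begin{equation}\label{eq:branch}
  g^C\in\overline{\fp\oR}\qquad\text{for all }g\in Q .
\end{equation}
By a \textsl{semivaluation} we mean a nonnegative valuation on a quotient domain, regarded as a function on the ring. Let $v_1$ and $v_2$ be semivaluations on $\oR$ that agree on $R$. Then \eqref{eq:branch} gives
\begin{equation}\label{eq:compare}
  v_1(Q)\le v_1(\fp)=v_2(\fp)\le C\,v_2(Q).
\end{equation}
The following example shows how this inequality can fail.

\begin{example}\label{ex:surface}
Let $k$ be a field, and let
\[
  R=k[[a+b,\,ab,\,a^2b]]\cong k[[x,y,z]]/(z^2-xyz+y^3).
\]
Then $\oR=k[[a,b]]$, and $ab$ lies in the conductor. The semivaluations $v_1(u)=\operatorname{ord}_au(a,0)$ and $v_2(u)=\operatorname{ord}_bu(0,b)$ agree on $R$. For $Q_j=(b-a^j)$, we have $v_1(Q_j)=j$ and $v_2(Q_j)=1$. By \eqref{eq:compare}, any constant that works for $Q_j\cap R$ is at least $j$.

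Nevertheless, the symbolic and adic topologies agree for every prime $\fp$ of $R$. Only primes of height one need checking. For these, $\fp^r\supseteq\fp^{(r)}\cap\fm^i$ for some $i$, where $\fm$ is the maximal ideal. Chevalley's lemma gives $\fp^{(q)}\subseteq\fm^i$ for $q\gg0$.
\end{example}

\begin{proof}[Proof that $(ii)$ implies $(iii)$]
Let $C$ be as in $(ii)$, and let $\fm$ be a maximal ideal of height $d\ge2$. We may assume that $c\in\fm$.

\step{1}{Only one prime of $\oR$ lies over $\fm$.}
By going-up, some prime $\fm_1$ over $\fm$ has height $d$. Suppose that $\fm_2$ is another prime over $\fm$. Choose $g\in\fm_1$ outside $\fm_2$ and outside the minimal primes of $c\oR$. Let $Q\subseteq\fm_1$ be a minimal prime of $g\oR$. It has height one, so $c\notin Q$. By \eqref{eq:branch}, $g^C\in\overline{\fm\oR}\subseteq\fm_2$, a contradiction.

\smallskip
Put $A=\widehat{R_\fm}$. By Step 1, $A'=\oR\otimes_RA$ is a complete normal local domain of dimension $d$. Let $\fn$ be its maximal ideal. Suppose that \eqref{eq:inj} is not injective. Choose $\fq\in\Spec A$ maximal among the primes having two distinct primes $\fq_1,\fq_2\subseteq A'$ above them.

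\step{2}{We have $\dim A/\fq=1$.}
The prime $\fq$ is not maximal, because $A'$ is local. By incomparability, there is an $a\in(\fq_1+\fq_2)\cap A$ outside $\fq$. If $\dim A/\fq\ge2$, then some prime $\fq'\supsetneq\fq$ does not contain $a$. By going-up, there are primes over $\fq'$ containing $\fq_1$ and $\fq_2$, respectively. They are distinct since $a\notin\fq'$. This contradicts the choice of $\fq$.

\smallskip
For a prime $\fP\subseteq A'$ with $\dim A'/\fP=1$, put $v_\fP(u)=\length A'/(\fP+uA')$ for $u\notin\fP$, and $v_\fP(u)=\infty$ for $u\in\fP$. This is a multiple of the semivaluation given by the normalization of $A'/\fP$, which is a discrete valuation ring. The normalization of $A/\fq$ is also a discrete valuation ring. So suitable positive multiples $v_1$ and $v_2$ of $v_{\fq_1}$ and $v_{\fq_2}$ agree on $A$. We will contradict \eqref{eq:compare} using curves that approximate $\fq_1$.

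By prime avoidance, choose $y_1,\dots,y_{d-1}\in\fq_1$ forming part of a system of parameters, with $y_1\notin\fq_2$. Choose $y\in\fq_1$ outside the other minimal primes of $(y_1,\dots,y_{d-1})$. Then $\fq_1^\alpha\subseteq(y_1,\dots,y_{d-1},y)$ for some $\alpha$. Finally, choose $t$ so that $y_1,\dots,y_{d-1},t$ is a system of parameters, and let $e_0$ be its multiplicity.

\step{3}{For all large $N$, there is a prime $\fP\subseteq A'$ with $\dim A'/\fP=1$ and $c\notin\fP$ such that
\[
  v_\fP(t)\le e_0,\qquad v_\fP(\fq_1)\ge\frac{N}{\alpha e_0},\qquad v_2(\fP\cap\oR)\le v_2(y_1).
\]}
By prime avoidance for cosets, we can successively choose $g_1,\dots,g_{d-1}\in\oR$ with $g_i\equiv y_i\pmod{\fn^N}$ such that $c,g_1,\dots,g_{d-1}$ is a system of parameters of $A'$. For $N$ large, $v_2(g_1)=v_2(y_1)$, and $(\underline g,t)=(y_1,\dots,y_{d-1},t)$ by Nakayama's lemma.

Let $\fP$ range over the minimal primes of $\underline gA'$. None of them contains $c$, and each satisfies the third inequality. Whenever $\underline g,u$ is a system of parameters, the associativity formula for multiplicities gives
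\[
  e(\underline g,u)=\sum_\fP m_\fP\,v_\fP(u),
\]
with positive integers $m_\fP$ that do not depend on $u$. Taking $u=t$ shows that $v_\fP(t)\le e_0$ for all $\fP$, and that $\sum_\fP m_\fP\le e_0$.

We claim that $v_\fP(y)\ge N/e_0$ for some $\fP$. This is clear if some $\fP$ contains $y$. Otherwise $\underline g,y$ is a system of parameters contained in $\fq_1+\fn^N$. The ideals $\fq_1+\fn^j$, for $j\ge1$, have distinct integral closures, since $v_1$ takes distinct values on them. By Rees's theorem \cite[Theorem 11.3.1]{SH06}, their multiplicities strictly increase with $j$. So $e(\underline g,y)\ge e(\fq_1+\fn^N)\ge N$, and the claim follows.

For this $\fP$ we also have $v_\fP(y_i)\ge N$, because $y_i\in\fP+\fn^N$. Hence $\alpha\,v_\fP(\fq_1)\ge N/e_0$.

\step{4}{Conclusion.}
The conductor of $A'/\fq_1$ is nonzero. So there is a $j$, independent of $N$, such that $t^j\in uA'+\fq_1$ for every $u\in A'$ with $v_1(u)\le C\,v_2(y_1)$. Let $\fP$ be as in Step 3. By \eqref{eq:compare}, applied to $Q=\fP\cap\oR$, the prime $\fP$ contains such an element $u$. Thus $t^j\in\fP+\fq_1$, and
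\[
  je_0\ge v_\fP(t^j)\ge v_\fP(\fq_1)\ge\frac N{\alpha e_0}.
\]
This is false for large $N$.
\end{proof}

\end{document}
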